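# Second-order Calderón–Zygmund estimates for the $p$-Laplacian: the sharp range in the plane and a Liouville criterion in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the conjecture that $\Delta_pu\in L^q$ implies $|Du|^{p-2}Du\in W^{1,q}$. For a given $p\neq2$ it was known only in a bounded range $1<q<2+\sigma_0$. We settle it in the plane: it holds for all $q<\infty$ if $p\ge2$, and exactly for $q<q_p$ if $p<2$, where $q_p>3$ is explicit. In every dimension, its validity for all $q$ is equivalent to a Liouville theorem. We prove that theorem for $2\le p\le2.09$, which also gives the $C^{p'}$ conjecture on an interval independent of the dimension. For $q\ge2$ the estimates hold up to the boundary.

## 1. Introduction

Let $n\ge2$, $1<p<\infty$, $p'=p/(p-1)$ and $A(\xi)=|\xi|^{p-2}\xi$. The *stress* of $u$ is $V=A(Du)$, so $\Delta_pu=\operatorname{div}V$. We say that **CZ($q$) holds** if every $u\in W^{1,p}(B_1)$ with $\Delta_pu=f\in L^q(B_1)$ satisfies $V\in W^{1,q}(B_{1/2})$ and
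$$
\|DV\|_{L^q(B_{1/2})}\le C(n,p,q)\big(\|f\|_{L^q(B_1)}+\|V\|_{L^1(B_1)}\big).\tag{1}
$$
For $p=2$ and $1<q<\infty$ this is the Calderón–Zygmund theorem. The conjecture that $f\in L^q_{\rm loc}$ implies $V\in W^{1,q}_{\rm loc}$ for $p\ne2$ is stated by Guarnotta and Mosconi [GM].

### Previous results

- Cianchi and Maz'ya [CM] proved the case $q=2$, locally and up to the boundary.
- Differentiability of $V$ of order less than one was obtained in [AKM] for measure data, and in [BDW] for $n=2$, $p\ge2$ with arbitrarily large integrability exponents.
- Guarnotta and Mosconi [GM] treated $|q-2|\le\delta(n,p)$, $|p-2|\le\delta(n,q)$, and cylindrical solutions.
- The best general result is due to De Filippis, Kuusi and Mingione [DKM, Theorem 1]: CZ($q$) holds for $1<q<2+\sigma_0(n,p)$, where $\sigma_0>0$ comes from Gehring's lemma.

There is also a known obstruction ([BDW], [DKM, Remark 1.7]). Put
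$$
\beta_p=\frac{p+\sqrt{p^2+12p-12}}6,\qquad\text{and}\qquad q_p=\frac2{1-\beta_p}\quad\text{for }p<2.
$$
For $p<2$, a planar $p$-harmonic function rules out $q>q_p$.

To my knowledge, the range between $2+\sigma_0$ and $q_p$ was open, and there was no pair $(n,p)$ with $p\ne2$ for which CZ($q$) was known for all $q$.

### New results

**Theorem A (the plane).** *Let $n=2$ and $1<q<\infty$.*

1. *If $p\ge2$, then CZ($q$) holds.*
2. *If $1<p<2$, then CZ($q$) holds if and only if $q<q_p$.*

*In particular, CZ($q$) holds for all $p>1$ when $q\le3$.*

In general dimension, let $\beta^*=\beta^*(n,p)$ be the supremum of the numbers $\beta\ge0$ with the following property: every entire $p$-harmonic function $h$ with $|Dh|^{p-1}\le C(1+|x|)^\beta$ is affine. The classical $C^{1,\alpha}$ estimate gives $\beta^*>0$. Set
$$
q^*=2+\frac n{n-1}\cdot\frac{\beta^*}{1-\beta^*}\ \text{ if }\beta^*<1,\qquad q^*=\infty\ \text{ if }\beta^*\ge1 .
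$$

**Theorem B (all dimensions).** *Let $2\le q<q^*$.*

1. *CZ($q$) holds.*
2. *Let $\Omega$ be a bounded $C^3$ domain and $f\in L^q(\Omega)$. If $p<2n/(n+2)$, assume also that $f$ is bounded. Let $u\in W^{1,p}(\Omega)$ solve $\Delta_pu=f$ with homogeneous Dirichlet or Neumann conditions. Then*
$$
C^{-1}\|f\|_{L^q(\Omega)}\le\|V\|_{W^{1,q}(\Omega)}\le C\|f\|_{L^q(\Omega)},\qquad C=C(n,p,q,\Omega).
$$

**Theorem C (a dimension-free Liouville theorem).** *If $n\ge2$ and $2<p\le2.09$, then $\beta^*(n,p)>1$. Consequently, for these $p$, weak solutions of $\Delta_pu\in L^\infty$ belong to $C^{1,1/(p-1)}_{\rm loc}$.*

The last assertion is the $C^{p'}$ conjecture for these $p$. That conjecture was known for $n=2$ [ATU1], for $2<p<2+\varepsilon_n$ with $\varepsilon_n$ obtained by compactness [LL], and for $p\ge p_0(n)$ [MWZ1].

**Corollary D.** *CZ($q$) holds for all $1<q<\infty$ if and only if $\beta^*(n,p)\ge1$. In every dimension, this is the case*

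- *for $2\le p\le2.09$;*
- *for $p\ge p_0(n)$;*
- *for every $p>2$ for which the $C^{p'}$ conjecture is true.*

The range $q<2$ in Theorem A and Corollary D is quoted from the preprint [DKM]. The last two items of Corollary D use the preprints [MWZ1, MWZ2]. Everything else relies only on published results. For $n\ge3$, I do not decide whether $\beta^*\ge1$ when $2.09<p<p_0(n)$, and I do not determine the sharp range of $q$ when $p<2$.

### Method

The starting point is an idea of Pimentel, Santos and Teixeira [PST] for nonconvex fully nonlinear equations. When the homogeneous equation has no $C^{1,1}$ estimate, Caffarelli's $W^{2,q}$ argument [CC] can still be run with $C^{1,\alpha}$ cones in place of paraboloids. Approximation by homogeneous solutions then accelerates the decay of the level sets of the cones' *aperture function*.

For the $p$-Laplacian the right cones are $M^{1/(p-1)}|x-x_0|^{p'}/p'$, because their stress is the affine field $M(x-x_0)$. As in [CP], we measure the opening in an averaged sense, by
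$$\Theta=\big(\mathcal M|DV|^2\big)^{1/2},$$
where $\mathcal M$ is the centred maximal operator.

The new step is Lemma 4. It approximates the *derivative* of the stress strongly in $L^2$, uniformly across the degenerate and nondegenerate regimes.

## 2. Preliminaries

We write $(DV)_{ij}=\partial_jV^i$, use the Frobenius norm, and denote the mean of $g$ over $B$ by $(g)_B$. A *$p$-harmonic stress* is a field $W=A(Dh)$ with $\Delta_ph=0$. This class is invariant under $W\mapsto\lambda W(x_0+r\,\cdot)$.

We use two known results.

**(R1)** [Di, To, Li] A $p$-harmonic function satisfies $\|Dh\|_{C^{0,\alpha_0}(B_{3/4})}\le C\operatorname{osc}_{B_1}h$ for some $\alpha_0(n,p)>0$. By classical elliptic theory it is real analytic where $Dh\neq0$. Weak solutions with bounded $f$ are $C^1$. They are $C^1$ up to the boundary under homogeneous Dirichlet or Neumann conditions on a bounded $C^2$ domain.

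**(R2)** [CM] Both parts of Theorem B hold for $q=2$.

If a $p$-harmonic stress satisfies $\frac12\le|W|\le2$ in $B_{2r}$, then
$$
\sup_{B_r}|DW|\le C\min\big\{r^{-1},\ (|DW|^2)_{B_{2r}}^{1/2}\big\}.\tag{2}
$$
Indeed, take $r=1$. The function $\partial_ih-(\partial_ih)_{B_2}$ solves $\operatorname{div}(DA(Dh)Dv)=0$. The coefficients are uniformly elliptic and, by (R1), uniformly Hölder continuous in $B_{3/2}$. Since $|DW|\approx|D^2h|$, the Schauder and Poincaré inequalities give (2).

For $z\ne0$ put
$$
P(z)=I+(p'-2)\frac{z\otimes z}{|z|^2},
$$
and put $P(0)=I$. Then $A^{-1}(z)=|z|^{p'-2}z$ has derivative $|z|^{p'-2}P(z)$ at $z\neq0$.

Let $K=\max\{p-1,1/(p-1)\}$. Suppose that $S=P(z)X$ is symmetric, and use an orthonormal basis whose first vector is parallel to $z$. Then $X_{ij}=\mu_iS_{ij}$ with $\mu_i\in\{1,p-1\}$, and $\mu_i=1$ for $i>1$. Hence, as in [CM, GM],
$$
X_{ij}X_{ji}\ge K^{-1}X_{ij}^2\quad\text{for all }i,j,\qquad\text{so}\qquad|X|^2\le K\operatorname{tr}(X^2).\tag{3}
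$$

Finally, for $W\in W^{1,2}_{\rm loc}$ and compactly supported $\Phi\in W^{1,2}$, integration by parts and density give
$$
\int\operatorname{tr}(DW\,D\Phi)=\int\operatorname{div}W\,\operatorname{div}\Phi.\tag{4}
$$

## 3. The homogeneous equation

Call $W\in W^{1,2}_{\rm loc}$ a *null field* if $\operatorname{div}W=0$ and $P(W)DW$ is symmetric a.e. Recall that $DW=0$ a.e. on $\{W=0\}$. Every $p$-harmonic stress is a null field: it lies in $W^{1,2}_{\rm loc}$ by (R2), and $P(W)DW=|W|^{2-p'}D^2h$ where $W\ne0$.

For $p$-harmonic stresses, part (b) of the next lemma is due to Sarsa [Sa].

**Lemma 1.** *Let $W$ be a null field in $B_2$.*

*(a) $\sup_{B_1}|W|\le C\|W\|_{L^2(B_2)}$.*

*(b) If $0\le\kappa<\frac n{n-1}$ and $|W|\le1$, then $\int_{B_1\cap\{W\neq0\}}|W|^{-\kappa}|DW|^2\le C(n,p,\kappa)$.*

*Proof.* Let $X=DW$, $\tau>0$, $m=(\tau^2+|W|^2)^{1/2}$ and $\kappa'=\kappa|W|^2/m^2\in[0,\kappa]$. In a basis whose first vector is parallel to $W$,
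$$
\operatorname{tr}\big(X\,D(m^{-\kappa}W)\big)=m^{-\kappa}\Big[(1-\kappa')X_{11}^2+(2-\kappa')\sum_{j>1}X_{1j}X_{j1}+\sum_{i,j>1}X_{ij}^2\Big].
$$
Since $\operatorname{tr}X=0$, we have $X_{11}^2\le(n-1)\sum_{i,j>1}X_{ij}^2$. By (3) and $\kappa<\frac n{n-1}\le2$, the bracket is at least $c|X|^2$ with $c=c(n,p,\kappa)>0$. For $0\le\varphi\in C_c^\infty(B_2)$, identity (4) with $\Phi=\varphi m^{-\kappa}W$ therefore gives
$$
c\int\varphi\,m^{-\kappa}|X|^2+\int m^{-\kappa}\,XW\cdot D\varphi\le0.\tag{5}
$$

(a) Take $\kappa=1$ and write $X=P(W)^{-1}S$ with $S$ symmetric. Then $m\,Dm=X^TW=(p-1)SW$, so
$$m^{-1}XW=(p-1)^{-1}P(W)^{-1}Dm.$$
By (5), $m$ is a weak subsolution of the uniformly elliptic operator $\operatorname{div}(P(W)^{-1}D\,\cdot)$. Apply the local maximum principle [GT, Theorem 8.17] and let $\tau\to0$.

(b) Take $\varphi=\eta^2$ for a cutoff $\eta$. Young's inequality gives $\int\eta^2m^{-\kappa}|X|^2\le C\int m^{2-\kappa}|D\eta|^2$. Let $\tau\to0$. ∎

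**Lemma 2.** *Let $0<\beta<\beta^*$. If $W$ is a $p$-harmonic stress in $B_1$ with $|W|\le1$ and $W(0)\neq0$, then*
$$|DW(0)|\le C(n,p,\beta)\,|W(0)|^{1-1/\beta}.$$

*Proof.* We first show that
$$
N(W):=\sup_{0<r\le1}\frac{\sup_{B_r}|W|}{|W(0)|+r^\beta}\le C.\tag{6}
$$
Suppose that $N_k=N(W_k)\to\infty$. Each $N_k$ is finite, so we can choose $r_k$ at which the quotient is at least $N_k/2$. Then $r_k^\beta\le2/N_k\to0$. The fields $\widetilde W_k=W_k(r_k\,\cdot)/\sup_{B_{r_k}}|W_k|$ satisfy
$$
|\widetilde W_k(0)|\le\frac2{N_k},\qquad\sup_{B_1}|\widetilde W_k|=1,\qquad\sup_{B_R}|\widetilde W_k|\le2R^\beta\quad(1\le R\le1/r_k).
$$
By (R1), a subsequence converges locally uniformly to an entire $p$-harmonic stress. The limit is nonconstant and has growth exponent at most $\beta$. This contradicts $\beta<\beta^*$ and proves (6).

Now put $r=|W(0)|^{1/\beta}$ and $\widetilde W=W(r\,\cdot)/|W(0)|$. Then $|\widetilde W(0)|=1$, and $|\widetilde W|\le C$ in $B_1$ by (6). By (R1), $\frac12\le|\widetilde W|\le2$ in a ball of fixed radius. Hence $|D\widetilde W(0)|\le C$ by (2), which is the claim. ∎

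**Proposition 3.** *Let $2\le s<q^*$. Every $p$-harmonic stress in $B_8$ satisfies*
$$\|DW\|_{L^s(B_1)}\le C(n,p,s)\,\|DW\|_{L^2(B_8)}.$$

*Proof.* Normalize $\|DW\|_{L^2(B_8)}=1$ and let $c=(W)_{B_8}$. Then $\|W-c\|_{L^2(B_8)}\le C$, and Lemma 1(a) gives
$$M:=\sup_{B_4}|W|\le C(1+|c|).$$

Since $s<q^*$, we can choose $\beta<\min\{\beta^*,1\}$ with
$$\kappa:=(s-2)(1/\beta-1)<\frac n{n-1}.$$
Put $\widetilde W=W/M$. Lemma 2, applied at each point of $B_1\cap\{W\neq0\}$, gives $|D\widetilde W|^s\le C|\widetilde W|^{-\kappa}|D\widetilde W|^2$ there. By Lemma 1(b), $\|DW\|_{L^s(B_1)}\le CM$. This proves the claim when $|c|\le c_0$, for any fixed $c_0$.

Suppose that $|c|>c_0\ge1$. Then $W/|c|$ is uniformly bounded in $B_4$, so by (R1) it has a uniform modulus of continuity in $B_2$. Its $L^2$ distance from the unit vector $c/|c|$ is at most $C/c_0$. If $c_0=c_0(n,p)$ is large, it follows that $\frac12\le|W|/|c|\le2$ in $B_2$. Then (2) gives $\sup_{B_1}|DW|\le C$. ∎

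## 4. Approximation and decay of the aperture

To treat the boundary at the same time, we allow a variable metric. A pair $(E,V)$ is *admissible* in a ball $B$ if

- $E$ is a Lipschitz matrix field with $|E-I|\le\frac12$;
- $V=A(E\,Du)$ for some $u\in C^1(B)$, and $V\in W^{1,2}(B)$.

Its *datum* is
$$F=|\operatorname{div}(E^TV)|+|DE|\,|V|.$$
For $E=I$ this is $|\Delta_pu|$. The rescaled pair $\big(E(y+r\,\cdot),\,V(y+r\,\cdot)/(\lambda r)\big)$ is admissible with datum $F(y+r\,\cdot)/\lambda$.

On the open set $\{V\ne0\}$ we have $Du=E^{-1}A^{-1}(V)\in W^{1,2}_{\rm loc}$, and
$$|V|^{2-p'}D^2u=E^{-1}P(V)DV+O(|DE||V|).$$
The left side is symmetric, and $DV=0$ a.e. on $\{V=0\}$. Therefore, a.e. in $B$,
$$
|\operatorname{div}V|+\big|\operatorname{skew}\big(P(V)DV\big)\big|\le C\big(F+|E-I|\,|DV|\big).\tag{7}
$$

**Lemma 4 (approximation).** *Let $2<s<q^*$. There is $C_1=C_1(n,p,s)$ such that for every $\varepsilon>0$ there is $\delta>0$ with the following property. Suppose $(E,V)$ is admissible in $B_8$ and*
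$$|E-I|\le\delta,\qquad(|DV|^2)_{B_8}\le1,\qquad(F^2)_{B_8}\le\delta^2.$$
*Then there is a matrix field $Y$ with*
$$(|Y|^s)_{B_1}\le C_1,\qquad(|DV-Y|^2)_{B_1}\le\varepsilon.$$

No bound on $V$ itself is assumed.

*Proof.* Consider any sequence $(E_k,V_k)$ satisfying the hypotheses with $\delta_k\to0$. It suffices to show that a subsequence of $DV_k$ converges strongly in $L^2(B_1)$ to a field whose $L^s(B_1)$ norm is at most $C(n,p,s)$.

*Step 1: the weak limit.* Put $c_k=(V_k)_{B_8}$ and $P_k=P(V_k)$. Along a subsequence, $V_k-c_k\to W_0$ weakly in $W^{1,2}(B_8)$, strongly in $L^2$, and a.e. By (7),
$$
\operatorname{div}V_k\to0,\qquad P_kDV_k-S_k\to0\qquad\text{in }L^2(B_8),\tag{8}
$$
where $S_k$ is the symmetric part of $P_kDV_k$. After passing to a further subsequence, one of two cases occurs.

- *Degenerate case:* $c_k\to c$. Put $W=W_0+c$, $P_\infty=P(W)$ and $G=\{W\ne0\}$.
- *Nondegenerate case:* $|c_k|\to\infty$ and $c_k/|c_k|\to e$. Put $W=W_0$, $P_\infty=P(e)$ and $G=B_8$.

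In both cases $P_k\to P_\infty$ a.e. on $G$, and $DW=0$ a.e. off $G$. The matrices $P_k$ and $P_k^{-1}$ are uniformly bounded. Hence $1_GP_kDV_k\rightharpoonup S:=P_\infty DW$ in $L^2$. By (8), $S$ is symmetric and $\operatorname{div}W=0$.

*Step 2: strong convergence.* Since $S=0$ off $G$, dominated convergence gives $P_k^{-1}S\to DW$ in $L^2$. Thus $Z_k=V_k-c_k-W_0$ satisfies
$$
DZ_k-P_k^{-1}(S_k-S)\to0,\qquad\operatorname{div}Z_k\to0,\qquad Z_k\to0\qquad\text{in }L^2(B_8).
$$
Inequality (3) applies to $P_k^{-1}(S_k-S)$, and $DZ_k$ is bounded in $L^2$. For $\eta\in C_c^\infty(B_8)$ we obtain, using (4),
$$
\begin{aligned}
\int\eta^2|DZ_k|^2&\le K\int\eta^2\operatorname{tr}\big((DZ_k)^2\big)+o(1)\\
&=K\int\operatorname{tr}\big((D(\eta Z_k))^2\big)+o(1)\\
&=K\int\big(\operatorname{div}(\eta Z_k)\big)^2+o(1)\longrightarrow0 .
\end{aligned}
$$
So $DV_k\to DW$ in $L^2(B_1)$.

*Step 3: regularity of the limit.* By lower semicontinuity, $(|DW|^2)_{B_8}\le1$.

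In the nondegenerate case, $P(e)W$ has symmetric derivative. Hence $P(e)W=Dv$ with $\operatorname{div}(P(e)^{-1}Dv)=0$. This equation has constant coefficients, so $\sup_{B_1}|DW|\le C$.

In the degenerate case, $W$ is a null field, and it is locally bounded by Lemma 1(a). We claim that $A^{-1}(W)$ is curl free.

- If $p\ge2$, then $A^{-1}$ is continuous with at most linear growth. So the gradients $E_k^{-1}A^{-1}(V_k)$ converge to $A^{-1}(W)$ in $L^2$.
- If $p<2$, then $A^{-1}$ is $C^1$. The chain rule gives $D(A^{-1}(W))=|W|^{p'-2}S$, which is symmetric.

Thus $W=A(Dh)$ with $h$ locally Lipschitz. Since $\operatorname{div}W=0$, the function $h$ is $p$-harmonic. Proposition 3 now bounds $\|DW\|_{L^s(B_1)}$. ∎

Let $Q_0=(-\frac12,\frac12)^n$ and $L=17\sqrt n$.

**Proposition 5.** *Let $2<q<q^*$. There are $\delta,C>0$, depending only on $n,p,q$, such that every admissible pair in $B_L$ with $|E-I|\le\delta$ satisfies*
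$$\|DV\|_{L^q(Q_0)}\le C\big(\|DV\|_{L^2(B_L)}+\|F\|_{L^q(B_L)}\big).$$

*Proof.* Fix $s\in(q,q^*)$ and define
$$\Theta=\big(\mathcal M(|DV|^21_{B_L})\big)^{1/2},\qquad\Gamma=\big(\mathcal M(F^21_{B_L})\big)^{1/2}.$$
Let $T\ge2^{n/2}$, to be chosen below. Take $\delta$ from Lemma 4 with $\varepsilon=T^{2-s}$.

*Claim.* Let $Q\subsetneq Q_0$ be a dyadic cube whose parent contains a point $y$ with $\Theta(y)\le\lambda$ and $\Gamma(y)\le\delta\lambda$. Then
$$
|Q\cap\{\Theta>T\lambda\}|\le C_2T^{-s}|Q|,\qquad C_2=C_2(n,p,s).\tag{9}
$$

To prove this, let $\ell$ be the diameter of the parent and put $B=B_{2\ell}(y)$. Since $B_{16\ell}(y)\subset B_L$, the rescaled Lemma 4 gives $Y$ with
$$(|Y|^s)_B\le C_1\lambda^s,\qquad(|DV-Y|^2)_B\le\varepsilon\lambda^2.$$

Let $x\in Q$ with $\Theta(x)>T\lambda$. If $r\ge\ell$, then $B_r(x)\subset B_{2r}(y)$, so the mean of $|DV|^21_{B_L}$ over $B_r(x)$ is at most $2^n\lambda^2\le T^2\lambda^2$. If $r<\ell$, then $B_r(x)\subset B$. Hence $\mathcal M(|DV|^21_B)(x)>T^2\lambda^2$.

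It follows that $\mathcal M(|DV-Y|^21_B)(x)$ or $\mathcal M(|Y|^21_B)(x)$ exceeds $T^2\lambda^2/4$. By the weak $L^1$ and strong $L^{s/2}$ bounds for $\mathcal M$, such points have measure at most $C(\varepsilon T^{-2}+T^{-s})|B|$. This proves (9).

Fix $T$ so large that $\varrho:=C_2T^{-s}\le\frac12T^{-q}$. We may assume $DV\not\equiv0$. By the weak $L^1$ bound, there is $\lambda_0=C\|DV\|_{L^2(B_L)}$ with $|\{\Theta>\lambda_0\}|\le\varrho$. Put
$$a_k=|Q_0\cap\{\Theta>T^k\lambda_0\}|,\qquad b_k=|Q_0\cap\{\Gamma>\delta T^k\lambda_0\}|.$$

We use the cube lemma [CC, Lemma 4.2]. It states that if $\mathcal A\subset\mathcal B\subset Q_0$, $|\mathcal A|\le\varrho$, and every dyadic cube with $|\mathcal A\cap Q|>\varrho|Q|$ has its parent contained in $\mathcal B$, then $|\mathcal A|\le\varrho|\mathcal B|$. Together with (9) it gives
$$a_{k+1}\le\varrho\,(a_k+b_k).$$
Multiply by $T^{(k+1)q}$, sum over finitely many $k$, and absorb. Since $\mathcal M$ is bounded on $L^{q/2}$, we get
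$$
\sum_{k\ge0}T^{kq}a_k\le2+\sum_{k\ge0}T^{kq}b_k\le2+C\lambda_0^{-q}\int\Gamma^q\le2+C\lambda_0^{-q}\int_{B_L}F^q.
$$
Hence $\int_{Q_0}\Theta^q\le C\lambda_0^q+C\int_{B_L}F^q$. Finally, $|DV|\le\Theta$ a.e. ∎

## 5. Proof of Theorem B

By (R2) we may assume $q>2$.

**Interior estimate.** Let $f_j$ be mollifications of $f$, and solve $\Delta_pu_j=f_j$ with $u_j\in u+W_0^{1,p}(B_{7/8})$. Since $f=\operatorname{div}V$ with $V\in L^{p'}$, we have $f_j\to f$ both in $L^q(B_{7/8})$ and in $W^{-1,p'}(B_{7/8})$. The standard monotonicity inequalities for $A$ give $u_j\to u$ in $W^{1,p}$. Hence $V_j=A(Du_j)\to V$ in $L^{p'}$.

By (R1) and (R2), the pair $(I,V_j)$ is admissible in $B_{3/4}$, and
$$\|DV_j\|_{L^2(B_{3/4})}\le C\big(\|f_j\|_{L^2(B_{7/8})}+\|V_j\|_{L^1(B_{7/8})}\big).$$
Cover $B_{1/2}$ by finitely many small cubes, apply the rescaled Proposition 5 to each, and let $j\to\infty$. This gives (1).

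The same approximation works for every $q>1$. It shows that weak solutions are locally limits of approximations in the sense of [DKM], so their theorem applies in our setting.

**Global estimate.** First let $f$ be bounded. Then $u\in C^1(\overline\Omega)$ and $V\in W^{1,2}(\Omega)\cap C(\overline\Omega)$.

Take a boundary point as the origin, with inner normal $e_n$. Let $\phi(y')$ be the graph parametrization of $\partial\Omega$, and let $\nu(y')$ be the inner unit normal. The map
$$\Psi(y)=\phi(y')+y_n\nu(y')$$
is a $C^2$ diffeomorphism near $0$ with $D\Psi(0)=I$. The matrix $g=D\Psi^TD\Psi$ has block form $\operatorname{diag}(g',1)$. For $y_n\ge0$ set
$$
J=\det D\Psi,\qquad R=D\Psi\,g^{-1/2},\qquad E=J^{1/p}g^{-1/2},\qquad\tilde u=u\circ\Psi.
$$
The matrix $R$ is orthogonal, and therefore
$$
\widetilde V:=A(E\,D\tilde u)=J^{1/p'}R^T(V\circ\Psi),\qquad E^T\widetilde V=J\,(D\Psi)^{-1}(V\circ\Psi).
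$$
By the Piola identity, $\operatorname{div}(E^T\widetilde V)=J\,(f\circ\Psi)$.

Let $\sigma$ be the reflection in $\{y_n=0\}$. Extend $E$ evenly. Extend $\tilde u$ oddly in the Dirichlet case and evenly in the Neumann case. By the boundary condition, the extension of $\tilde u$ is $C^1$.

Since $E$ commutes with $\sigma$, we have $\widetilde V(\sigma y)=\mp\sigma\widetilde V(y)$. The field $\widetilde V$ is continuous and is $W^{1,2}$ on each side of the hyperplane, so it is $W^{1,2}$ across it. Thus $(E,\widetilde V)$ is admissible in a small ball, in which $|E-I|\le\delta$. Its datum is even, and is at most $C(|f|+|V|)\circ\Psi$ for $y_n>0$.

Proposition 5 and a finite covering of $\overline\Omega$ give
$$\|DV\|_{L^q(\Omega)}\le C\big(\|f\|_{L^q(\Omega)}+\|V\|_{L^q(\Omega)}+\|DV\|_{L^2(\Omega)}\big)<\infty.$$
Absorb the middle term using $\|V\|_{L^q}\le\varepsilon\|DV\|_{L^q}+C_\varepsilon\|V\|_{L^2}$, and then apply (R2). This proves the upper bound.

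If $f$ is unbounded, then $p\ge2n/(n+2)$, so $L^q\subset(W^{1,p})^*$. Approximate $f$ in $L^q$ by bounded functions, of mean zero in the Neumann case, and pass to the limit as before. The lower bound follows from $f=\operatorname{div}V$. ∎

## 6. The plane

We compute $\beta^*$ by applying at infinity the hodograph method of Aronsson [Ar] and Iwaniec–Manfredi [IM]. The exponent and the extremal example are classical. See [MSTU] for recent estimates on planar $p$-harmonic functions.

**Proposition 6.** *$\beta^*(2,p)=\beta_p$ for all $1<p<\infty$. There is a nonconstant entire $p$-harmonic stress that is homogeneous of degree $\beta_p$.*

*Proof.* Identify $\mathbb R^2$ with $\mathbb C$. Let $h$ be entire, $p$-harmonic, nonaffine and of polynomial growth.

*Step 1: inverting the gradient near infinity.* The map $\zeta=h_{x_1}-ih_{x_2}$ is quasiregular [Ma]. By Stoilow factorization, $\zeta=\Pi\circ\chi$, where $\Pi$ is entire and $\chi$ is a quasiconformal homeomorphism of $\mathbb C$. Both $\chi$ and $\chi^{-1}$ grow at most polynomially [AIM]. Hence $\Pi$ is a polynomial, of some degree $N\ge1$.

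For large $\rho$, the equation $Dh(x)=\rho e^{i\theta}$ therefore has a continuous solution $x(\rho,\theta)$ with these properties:

- It is $2\pi N$-periodic in $\theta$ and parametrizes a neighbourhood of infinity, in which $Dh$ is locally injective.
- It tends to infinity with $\rho$, at most polynomially fast.
- The curve $\theta\mapsto x(\rho,\theta)$, $0\le\theta\le2\pi N$, has winding number $-1$ about $0$.

In this neighbourhood $\det D^2h\ne0$. To see this, subtract from $h$ its tangent plane at a point $x_0$, and let $d\ge2$ be the degree of the first nonzero Taylor term. This term solves the equation with coefficients frozen at $x_0$, so it is harmonic after a linear change of variables. Thus $Dh$ has local degree $-(d-1)$ at $x_0$. Local injectivity forces $d=2$, and then $\det D^2h(x_0)<0$.

*Step 2: the linear equation.* Put $\xi=\rho e^{i\theta}$ and $g=x\cdot\xi-h(x)$. Then $D_\xi g=x$ and $D^2_\xi g=(D^2h)^{-1}$. The $p$-Laplace equation becomes
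$$g_{\rho\rho}+(p-1)\big(\rho^{-1}g_\rho+\rho^{-2}g_{\theta\theta}\big)=0.$$
Expand $g$ in the modes $e^{im\theta}$, $m\in\frac1N\mathbb Z$. Each coefficient is a combination of $\rho^{\lambda_\pm(m)}$, where
$$\lambda_\pm(m)=\tfrac12\Big(2-p\pm\sqrt{(p-2)^2+4(p-1)m^2}\Big).$$
For $p=2$ and $m=0$ the two solutions are $1$ and $\log\rho$. We have $\lambda_-\le0$ and $\lambda_+(1)=1$, and $\lambda_+$ increases strictly to infinity with $|m|$.

By polynomial growth, only finitely many terms $\rho^{\lambda_+(m)}$ occur. The terms with exponent at most $1$ sum to a function with bounded gradient near infinity, because the Fourier coefficients on a fixed circle decay rapidly. Since $|x|\to\infty$, a term $\rho^{\lambda_+(m)}$ with $m>1$ must occur.

Let $m$ be the largest such index and put $\lambda=\lambda_+(m)$. For some $c>0$ and $\theta_0$, uniformly in $\theta$,
$$x=c\rho^{\lambda-1}\Big[e^{i\theta}\big(\lambda\cos(m\theta-\theta_0)-im\sin(m\theta-\theta_0)\big)+o(1)\Big].$$
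This curve has winding number $N-mN$. Hence $m=1+1/N\le2$, and
$$|x|\le C|Dh(x)|^{\lambda_+(2)-1}\quad\text{for large }|x|.$$
Since $(p-1)/(\lambda_+(2)-1)=\beta_p$, we obtain $|Dh|^{p-1}\ge c|x|^{\beta_p}$ near infinity. So $\beta^*\ge\beta_p$.

*Step 3: the example.* Take $g=\rho^\lambda\cos2\theta$ with $\lambda=\lambda_+(2)\in(1,4)$. On the unit circle $Dg$ has winding number $-1$, and
$$\partial_\theta\arg Dg=1-\frac{4\lambda}{\lambda^2\cos^22\theta+4\sin^22\theta}<0.$$
So $Dg$ is a homeomorphism of the plane and a diffeomorphism away from $0$. The Legendre transform $h$ of $g$ is $C^1$ and is $p$-harmonic away from $0$. Its stress is homogeneous of degree $\beta_p>0$, so it is also divergence free across $0$. ∎

**Proof of Theorem A.** The function $p\mapsto\beta_p$ is increasing, with $\beta_1=1/3$ and $\beta_2=1$. By Proposition 6, $q^*=\infty$ for $p\ge2$. For $p<2$,
$$q^*=2+\frac{2\beta_p}{1-\beta_p}=q_p>3.$$
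Theorem B gives CZ($q$) for $2\le q<q^*$, and [DKM] gives it for $1<q<2$.

For $p<2$, the example in Proposition 6 has $DW\not\equiv0$ homogeneous of degree $\beta_p-1$. Hence $DW\notin L^q(B_{1/2})$ whenever $q\ge q_p$. ∎

## 7. Proof of Theorem C

We prove a monotonicity formula for the Gaussian variance of $Dh$. The argument is a Gaussian version of Cordes' method. Lee and Lee [LL] use a related gap, at first order in $p-2$, for the gradient excess.

Put $\epsilon=p-2\in(0,0.09]$, and let $h$ be an entire $p$-harmonic function of polynomial growth, with stress $W$.

*Step 1: second derivatives.* The fields $(\tau^2+|W|^2)^{(p'-2)/2}W$ converge to $Dh$ as $\tau\to0$. Their derivatives are bounded by $C|W|^{p'-2}|DW|\,1_{\{W\ne0\}}$. Apply Lemma 1(b), rescaled, with $\kappa=2(2-p')<1$. It follows that $h\in W^{2,2}_{\rm loc}$ and that $\int_{B_R}|D^2h|^2$ grows at most polynomially. With $H=D^2h$, the equation reads
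$$\Delta h=-\epsilon\,\nu\cdot H\nu\quad\text{a.e.},\tag{10}$$
where $\nu=Dh/|Dh|$. On $\{Dh=0\}$ we have $H=0$ a.e., and we put $\nu=e_1$.

*Step 2: the variance.* Let $\gamma$ be the standard Gaussian measure. In this section, $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(\gamma)$. Define
$$\mathcal I(r)=\Big\|Dh(r\,\cdot)-\int Dh(r\,\cdot)\,d\gamma\Big\|^2.$$
By Step 1, $\mathcal I$ is $C^1$ on $(0,\infty)$. We will find $\alpha>1/(p-1)$, depending only on $p$, such that
$$r\,\mathcal I'(r)\ge2\alpha\,\mathcal I(r).\tag{11}$$
Replacing $h$ by $h(r\,\cdot)/r$, it suffices to treat $r=1$. Write $\mathcal I=\mathcal I(1)$.

Let $\mathcal N=x\cdot D-\Delta$, and let $h=\sum_kh_k$ be the Hermite expansion, so that $\mathcal Nh_k=kh_k$. Put
$$v=\sum_{k\ge2}h_k,\qquad\bar H=\int H\,d\gamma,\qquad Z=\|\mathcal Nv\|,\qquad Y=\|H-\bar H\|.$$
Then
$$\mathcal I=\sum_{k\ge2}k\|h_k\|^2,\qquad Z^2=\sum_{k\ge2}k^2\|h_k\|^2,\qquad Y^2=\sum_{k\ge3}k(k-1)\|h_k\|^2.$$
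Since $k-2\ge\frac12(k-1)$ for $k\ge3$,
$$Z^2-2\mathcal I\ge\tfrac12Y^2.\tag{12}$$

Apply the identity $\langle Dv,Dw\rangle=\langle\mathcal Nv,w\rangle$ to $w=x\cdot Dv=\mathcal Nv+\Delta v$, for which $Dw=Dv+Hx$. This gives
$$\tfrac12\mathcal I'(1)=\langle Dv,Hx\rangle=Z^2-\mathcal I+\langle\mathcal Nv,\Delta v\rangle.\tag{13}$$
The second equality is first checked for polynomials. It extends by density, since both sides are continuous on $W^{2,2}(\gamma)$.

*Step 3: the error term.* Rotate so that $\bar H=\operatorname{diag}(\lambda_1,\dots,\lambda_n)$ with $\lambda_1\ge\dots\ge\lambda_n$. Then
$$\nu\cdot\bar H\nu=\frac{\lambda_1+\lambda_n}2+\frac{\lambda_1-\lambda_n}2\,\omega$$
for a measurable function $\omega$ with $|\omega|\le1$.

The function $\psi=\frac12(x_1^2-x_n^2)$ is a product of two independent standard Gaussians. So $\|\psi\|=1$ and $\int|\psi|\,d\gamma=2/\pi$. Since $\mathcal Nh_2=\sum_i\lambda_i(x_i^2-1)$, we also have $\langle\mathcal Nv,\psi\rangle=\lambda_1-\lambda_n$.

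We use Buzano's inequality
$$2\langle z,a\rangle\langle z,b\rangle\le\big(\|a\|\|b\|+\langle a,b\rangle\big)\|z\|^2.$$
It is the Cauchy–Schwarz inequality for $b$ and the reflection of $a$ in the line $\mathbb Rz$. Because $\mathcal Nv$ has mean zero, it gives
$$\langle\mathcal Nv,\nu\cdot\bar H\nu\rangle=\tfrac12\langle\mathcal Nv,\psi\rangle\langle\mathcal Nv,\omega\rangle\le\tfrac14\Big(1+\frac2\pi\Big)Z^2\le0.41\,Z^2.$$
Moreover $\langle\mathcal Nv,\nu\cdot(H-\bar H)\nu\rangle\le ZY$. By (10),
$$\langle\mathcal Nv,\Delta v\rangle\ge-\epsilon\,(0.41\,Z^2+ZY).\tag{14}$$

*Step 4: monotonicity.* Combining (12), (13) and (14), for $\alpha>0$ we obtain
$$
\begin{aligned}
\tfrac12\mathcal I'(1)-\alpha\mathcal I&\ge\frac{1-\alpha}2Z^2+\frac{1+\alpha}4Y^2-\epsilon\,(0.41\,Z^2+ZY)\\
&\ge\Big(\frac{1-\alpha}2-0.41\,\epsilon-\frac{\epsilon^2}{1+\alpha}\Big)Z^2 .
\end{aligned}
$$
At $\alpha=1/(1+\epsilon)$, and for $\epsilon\le0.09$, the last coefficient equals
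$$\epsilon\Big(\frac1{2(1+\epsilon)}-0.41-\frac{\epsilon(1+\epsilon)}{2+\epsilon}\Big)\ge\epsilon\,(0.458-0.41-0.047)>0.$$
By continuity, (11) holds for some $\alpha>1/(p-1)$.

Thus $\mathcal I(r)\ge r^{2\alpha}\mathcal I(1)$ for $r\ge1$. If $|Dh|\le C(1+|x|)^{\alpha'}$ with $\alpha'<\alpha$, then $\mathcal I(1)=0$, so $h$ is affine. Hence $\beta^*\ge\alpha(p-1)>1$.

*Step 5: the $C^{p'}$ assertion.* Choose $1<\beta<\min\{\beta^*,p-1\}$ and put $\sigma=\beta/(p-1)\in(\frac1{p-1},1)$. Let $h$ be $p$-harmonic in $B_1$ with $|h|\le1$. By (R1) and the rescaled Lemma 2, the continuous field
$$|W|^{1/\beta-1}W=|Dh|^{1/\sigma-1}Dh$$
has uniformly bounded derivative in $B_{1/2}$ off its zero set. It is therefore Lipschitz there, and so $[Dh]_{C^{0,\sigma}(B_{1/2})}\le C$.

By [ATU2, Theorem 2], such a uniform estimate with $\sigma>1/(p-1)$ implies that solutions with bounded right-hand side are $C^{1,1/(p-1)}_{\rm loc}$. ∎

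## 8. Proof of Corollary D

If $\beta^*\ge1$, then Theorem B and [DKM] give CZ($q$) for all $1<q<\infty$.

Conversely, assume CZ($q$) for all $q$. Let $W$ be an entire $p$-harmonic stress with $|W|\le C(1+|x|)^\beta$ and $\beta<1$. Choose $q>n/(1-\beta)$. Applying (1) to $W(R\,\cdot)$ gives
$$\|DW\|_{L^q(B_{R/2})}\le CR^{\beta-1+n/q}\to0\qquad(R\to\infty).$$
So $W$ is constant, and $\beta^*\ge1$.

It remains to check the three listed cases. For $n=2$ they follow from Proposition 6, so let $n\ge3$.

- The case $p=2$ is classical, and $2<p\le2.09$ is Theorem C.
- By [MWZ1, Theorem 1.1], for $p\ge p_0(n)$ every entire $p$-harmonic function with $|h|\le C(1+|x|^{p'})$ is affine. Hence $\beta^*\ge1$.
- By [MWZ2, Corollary 2.5], if the $C^{p'}$ conjecture holds at $(n,p)$, then every entire $p$-harmonic function with $|Dh|\le C(1+|x|)^{1/(p-1)}$ is affine. Hence $\beta^*\ge1$. ∎
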